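\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tw}{\theta_{\rm w}}
\newcommand{\tc}{\theta^{\rm c}}
\newcommand{\ts}{\theta^{\rm s}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
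\DeclareMathOperator*{\osc}{osc}

\title[Attached Transonic Shocks Past Large Curved Wedges]
{Attached Transonic Shocks for the Full Euler Equations:
Large Curved Wedges, the Critical Angle, and Optimal Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady solutions of the two-dimensional full Euler equations with a
transonic shock attached to a curved wedge. For any uniform supersonic stream,
we construct global solutions of both weak and strong shock type past every
wedge whose inclination is nondecreasing and stays in the range allowed by the
shock polar, the sonic and critical angles included. No smallness is assumed.
If the inclination starts above the sonic angle and the scaled curvature is
bounded, a classical, uniformly subsonic flow without stagnation exists if and
only if the inclination never exceeds the critical angle. At the critical
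angle, the straight shock survives all small decreases of the inclination and
no increase. On the rest of the transonic arc, we prove existence, uniqueness,
and stability under perturbations of the wedge and the incoming flow that need
not decay, and we determine the optimal rates at the vertex and at infinity.
The proofs use the quasiregularity of the map formed by the pressure and the
flow angle.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns steady planar flows in which a supersonic stream meets a
curved wedge and becomes subsonic across a shock attached to the vertex. The
gas is polytropic with exponent $\gamma>1$ and obeys the full Euler equations
\begin{equation}\label{euler}
\nabla\cdot(\rho\uu)=0,\qquad
\nabla\cdot(\rho\uu\otimes\uu)+\nabla p=0,\qquad
\nabla\cdot(\rho\uu B)=0 .
\end{equation}
Here $\rho$ is the density, $p$ the pressure, and
$\uu=(u_1,u_2)=q(\cos\theta,\sin\theta)$ the velocity. The sound speed, Mach
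number, entropy function, and Bernoulli quantity are
\[
c=\sqrt{\gamma p/\rho},\qquad M=\frac qc,\qquad A=\frac p{\rho^\gamma},\qquad
B=\frac{q^2}2+\frac{c^2}{\gamma-1}.
\]
We write $U=(\uu,p,\rho)$ and $W=(p,\theta)$.

For a straight wedge in a uniform stream, the piecewise constant solutions are
read from the shock polar \cite{CF}. Its transonic part runs from the sonic
point $S$, through the point $T$ of maximal deflection, to the normal shock
$H$. The open arc $TS$ carries the weak transonic shocks, and the open arc $TH$
the strong ones. The deflections at $S$ and $T$ are the sonic angle $\ts$ and
the critical, or detachment, angle $\tc$.

The stability of these solutions was studied by S.~Chen--Fang \cite{ChenFang}
for potential flow, by Fang \cite{Fang} for Euler flow with constant $B$, and
by Yin--Zhou \cite{YZ} for strong shocks on sharp wedges. Chen--Chen--Feldman
\cite{CCF1} treated \eqref{euler} on the whole arc $TS$: small, algebraically
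decaying perturbations produce a unique nearby flow, which approaches its
asymptotic state at rate $|\xx|^{-\beta}$ for a small $\beta>0$. In \cite{CCF2},
they obtained the rates $|\xx|^{-1-\beta}$ on $TS$ and $|\xx|^{-\beta}$ on
$TH$, for some $\beta\in(0,1)$ depending on the background. See \cite{FLY,FX}
for uniqueness and \cite{GCF,CCX} for multidimensional wedges. All these
existence theorems are perturbative, and they exclude $T$. The results for
large bodies that we know of concern other configurations: hypersonic flow
\cite{HQ}, detached shocks at large Mach number \cite{BX}, and irrotational bow
shocks ahead of certain blunt wedges \cite{Elling}. Local solutions near $S$
for potential flow were constructed by Lai \cite{Lai}.

Our objective is to find out which restrictions in \cite{CCF1,CCF2} are
necessary. We obtain three answers.

\begin{enumerate}
\item \emph{Smallness is not needed if the wall turns into the flow.} In a
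uniform stream, every such wedge with inclination in $[\ts,\tc]$ carries a
global solution with a weak shock, and every such wedge with inclination in
$(0,\tc]$ carries one with a strong shock (Theorem \ref{thm-large}). For walls
turning the other way, a subsonic solution may fail to exist however little
the inclination varies (Theorem \ref{thm-non}).

\item \emph{Stability fails at $T$, but holds from one side}
(Theorems \ref{thm-crit} and \ref{thm-non}). Together with (1), this gives an
exact attachment criterion for a class of large wedges (Corollary \ref{cor}).

\item \emph{Decay of the perturbation is not needed} on $TS\cup TH$. When the
perturbation does decay, the solution inherits its rate up to an explicit
exponent, which is attained and cannot be improved. The same holds at the
vertex (Theorem \ref{thm-stab}).
\end{enumerate}

We start from the first-order elliptic system for $W$ in Lagrangian
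coordinates, as in \cite{Fang,FLY,CCF2}. We label each streamline by the
abscissa at which it crosses the shock. This fixes the domain and respects the
scaling. The entropy then enters only as a bounded coefficient, and a
contraction argument in suitable spaces gives (3). The exponents are the corner
eigenvalues of the linearized problem. Such eigenvalues go back to Guderley's
formal analysis \cite{Guderley} and determine the admissible weights in
\cite{GCF}.

For (1) and (2), we straighten the shock polar in the $(p,\theta)$--plane and
use degree theory. The main difficulty is to exclude stagnation, where
ellipticity is lost. A bound on the integral of the Jacobian of $W$ keeps
stagnation away from the shock, which controls the derivatives of the entropy.
The Hopf and Harnack inequalities for the stream function then exclude
stagnation everywhere. Quasiconformal methods for subsonic flow are classical
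\cite{Bers}. Maximum principles for $W$ were combined with the shock polar by
Fang--Liu--Yuan \cite{FLY} for straight wedges, and the differentiated stream
function equation was used to prove $u_1>0$ in nozzles by Xie--Xin \cite{XX}.

In \S2, we state the results. In \S3, we reduce the problem to a fixed sector.
Theorem \ref{thm-stab} is proved in \S4--\S5, Theorem \ref{thm-crit} in \S6,
Theorem \ref{thm-large} in \S7, and Theorem \ref{thm-non} in \S8. In \S9, we
list what is left open. The Appendix contains the facts used about the shock
polar.

\section{Mathematical Setup and the Main Theorems}

The wall is the graph $x_2=b(x_1)$, $x_1\ge0$, of a Lipschitz function with
$b(0)=0$, and $\tw=\arctan b'$ is its inclination. The shock $\cS$ is a graph
$x_2=\chi(x_1)$ issuing from the vertex $O$. The incoming flow $U^-$ lies above
$\cS$, and the downstream region is
\[
\Omega=\{\xx: x_1>0,\ b(x_1)<x_2<\chi(x_1)\}.
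\]
We parametrize the Rankine--Hugoniot and entropy conditions by the downstream
pressure $p\in(p^-,p_H)$, where $p_H$ is the pressure behind the normal shock:
\begin{equation}\label{RH}
\theta=\Theta(p,U^-),\qquad \chi'=\kappa(p,U^-),\qquad A=\sA(p,U^-),\qquad
B=B(U^-)\qquad\text{on }\cS .
\end{equation}

Fix a constant horizontal supersonic state $U_0^-$. We omit the second argument
in \eqref{RH} when it equals $U_0^-$. Let $p_S<p_T$ be the pressures at $S$ and
$T$. Then $\kappa$ and $\sA$ are increasing, $\Theta'>0$ for $p<p_T$,
$\Theta'<0$ for $p>p_T$, and $\Theta''(p_T)<0$. The two inverses of $\Theta$,
\[
P:[\ts,\tc]\to[p_S,p_T]\qquad\text{and}\qquad P:(0,\tc]\to[p_T,p_H),
\]
are the \emph{weak} and the \emph{strong branch}. A particle of the stream
$U_0^-$ that left the shock with pressure $\varpi$ and now has pressure $p$ has
Mach number $\sM(p,\varpi)$, where
\begin{equation}\label{mach}
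\sM^2(p,\varpi)=\frac{2B(U_0^-)}{\gamma\,\sA(\varpi)^{1/\gamma}\,p^{1-1/\gamma}}
-\frac2{\gamma-1}.
\end{equation}
This function decreases in both variables, $\sM(p_S,p_S)=1$, and
$\sM(p_H,p_H)>0$.

\begin{definition}
A pair $(U,\chi)$ is a \emph{regular solution} if:
\begin{enumerate}
\item[(a)] $\chi\in C^1(0,\infty)$ is Lipschitz, $\chi(0)=0$, and $\chi>b$ for
$x_1>0$;
\item[(b)] $U\in C^1(\Omega\cup\cS)$ satisfies \eqref{euler} and \eqref{RH};
\item[(c)] $W$ is continuous on $\overline\Omega\setminus\{O\}$, and
$\theta=\tw$ on the wall;
\item[(d)] $p$ and $\rho$ lie between positive constants, $\inf u_1>0$, and
$\sup M<1$.
\end{enumerate}
No limit is prescribed at $O$ or at infinity.
\end{definition}

For $k\in(0,1)\cup\{1,2\}$, $\lambda\in\R$, and a function $u$ on a set
$G\subset\{x_1>0\}$ or on $G=(0,\infty)$, put
\[
\|u\|_{k;\lambda;G}=\sup_{R>0}R^{-\lambda}\|u(R\,\cdot)\|_{C^k(G_R)},\qquad
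G_R=\{\xx:R\xx\in G,\ 1\le x_1\le2\}.
\]
We omit $G=(0,\infty)$. For $\lambda=0$, this norm is scale invariant and
imposes no decay.

Let $U_0^+$ be a state on $TS\cup TH$, with $W_0=(p_0,\theta_0)$, Mach number
$M_0^+$, and shock slope $\kappa_0=\kappa(p_0)$. Set
$k_0=(1-(M_0^+)^2)^{1/2}$. Define $\omega\in(0,\frac\pi2)$,
$\varphi\in(0,\pi)$, and $\lambda_-<0<\lambda_+$ by
\begin{equation}\label{exponents}
\begin{gathered}
\tan\omega=k_0\tan(\arctan\kappa_0-\theta_0),\qquad
\tan\varphi=\frac{\gamma p_0(M_0^+)^2}{k_0}\,\Theta'(p_0),\\
\lambda_+=\frac\varphi\omega,\qquad \lambda_-=\frac{\varphi-\pi}\omega .
\end{gathered}
\end{equation}
Fix $\alpha\in(0,1)$ and a thin sector
$\mathcal C=\{|x_2-\kappa_0x_1|<\eta x_1\}$. Let $U^-$ be a $C^2$ supersonic
solution in and above $\mathcal C$. We measure the perturbation by
\[
\cE_\lambda=\|\tw-\theta_0\|_{\alpha;\lambda}+\|U^--U_0^-\|_{2;\lambda;\mathcal C}.
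\]

\begin{theorem}[Stability and optimal rates]\label{thm-stab}
There are $\ve_0,\delta_0,C>0$, depending only on $\gamma,U_0^\pm,\alpha$, and
$\eta$, such that the following holds when $\cE_0\le\ve_0$.
\begin{enumerate}
\item[\rm(i)] There is a regular solution with $\cS\subset\mathcal C$ and
\[
\|U-U_0^+\|_{L^\infty(\Omega)}+\|W-W_0\|_{\alpha;0;\Omega}
+\|\chi'-\kappa_0\|_{\alpha;0}\le C\cE_0 .
\]
It is the only regular solution with $\cS\subset\mathcal C$,
$W\in C^\alpha_{\rm loc}(\overline\Omega\setminus\{O\})$, and
$\|U-U_0^+\|_{L^\infty}\le\delta_0$.

\item[\rm(ii)] For two such sets of data, in the coordinates $\xi\in K$ of
{\rm\S3},
\[
\|W-\tilde W\|_{\alpha;0;K}+\|\chi'-\tilde\chi'\|_{\alpha;0}\le C\Delta,\qquad
\Delta:=\|\tw-\tilde\theta_{\rm w}\|_{\alpha;0}+\|U^--\tilde U^-\|_{2;0;\mathcal C}.
\]

\item[\rm(iii)] For every $\lambda\in(\lambda_-,\lambda_+)$, there are
$\ve_\lambda,C_\lambda>0$ such that $\cE_0\le\ve_\lambda$ implies
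\[
\|W-W_0\|_{\alpha;\lambda;\Omega}+\|\chi'-\kappa_0\|_{\alpha;\lambda}
\le C_\lambda\cE_\lambda .
\]

\item[\rm(iv)] If $\cE_\lambda<\infty$ for some $\lambda<\lambda_-$, then
$|W-W_0|+|\chi'-\kappa_0|=O(x_1^{\lambda_-})$. If $\cE_\lambda<\infty$ for some
$\lambda>\lambda_+$, then $|W-W_0|+|\chi'-\kappa_0|=O(x_1^{\lambda_+})$.

\item[\rm(v)] Let $U^-=U_0^-$ and $\tw=\theta_0+\ve\mathsf g$, where
$0\le\mathsf g\in C_c^\infty(0,\infty)$, $\mathsf g\not\equiv0$, and $\ve>0$ is
small. Then $|W-W_0|$ lies between two positive multiples of
$|\xx|^{\lambda_-}$ near infinity, and between two positive multiples of
$|\xx|^{\lambda_+}$ near $O$.
\end{enumerate}
\end{theorem}

In the remaining theorems, $U^-=U_0^-$. Its Mach number is any number greater
than $1$.

\begin{theorem}[Large wedges]\label{thm-large}
Let $P$ be either branch. Let $b$ be any convex function such that
$I_b=[\tw(0+),\tw(\infty)]$ lies in the domain of $P$.
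\begin{enumerate}
\item[\rm(i)] There are a Lipschitz function $\chi$, with $\chi(0)=0$ and
$\inf(\chi-b)/x_1>0$, and a bounded weak solution of \eqref{euler} in
$\{x_1>0,\ x_2>b(x_1)\}$ that equals $U_0^-$ above $\cS$. The normal trace of
$\rho\uu$ on the wall is zero, $\nabla\cdot(\rho\uu A)\ge0$ with equality off
$\cS$, and
\[
M\le\sM(p_b,p_b)\le1\quad\text{in }\Omega,\qquad p_b:=\min P(I_b).
\]
The slope $\chi'$ takes values in $\kappa(P(I_b))$. The function $\chi$ is
convex for the weak branch and concave for the strong branch.

\item[\rm(ii)] Suppose that $P$ is the weak branch, $\tw(0+)>\ts$, and
$x_1\tw'\in L^\infty(0,\infty)$. Then the solution can be taken to be regular.
Moreover, $W$ tends to $(P(\tw(0+)),\tw(0+))$ at $O$ and to
$(P(\tw(\infty)),\tw(\infty))$ at infinity.
\end{enumerate}
\end{theorem}

\begin{theorem}[One-sided stability at the critical angle]\label{thm-crit}
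Let $U_T$ be the state at $T$, and let $\alpha\in(0,1)$. There are $\ve_0,C>0$
such that, if $\tw\le\tc$ and $\ve:=\|\tw-\tc\|_{\alpha;0}\le\ve_0$, then for
each branch $P$ there is a regular solution with $p=P(\theta)$ on $\cS$ and
$\|U-U_T\|_{L^\infty(\Omega)}\le C\sqrt\ve$.
\end{theorem}

\begin{theorem}[Non-existence]\label{thm-non}\
\begin{enumerate}
\item[\rm(i)] There is no regular solution if $\tw\ge\tc$ and
$\tw\not\equiv\tc$, or if $\liminf_{x_1\to\infty}\tw>\tc$.
\item[\rm(ii)] For any $0<\theta_1<\theta_2<\frac\pi2$, there is a smooth
nonincreasing $\tw$ with values in $[\theta_1,\theta_2]$ for which there is no
regular solution.
\end{enumerate}
\end{theorem}

Theorems \ref{thm-large}(ii) and \ref{thm-non}(i) give the following criterion.

\begin{corollary}\label{cor}
Let $b$ be convex, with $\tw(0+)>\ts$ and $x_1\tw'$ bounded. Then a regular
solution exists if and only if $\sup\tw\le\tc$.
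\end{corollary}

\begin{remark}
The hypotheses of \cite{CCF1,CCF2} make $\cE_0$ small, so Theorem
\ref{thm-stab} applies to their data. Let $U^\infty$ be the state with $W=W_0$
and with the values of $A$ and $B$ carried by the given streamline. Then
$|U-U^\infty|\le C|W-W_0|$, so (iii)--(v) give the rate of convergence to the
asymptotic state. On $TS$, we have $\lambda_-<-1$, and $\lambda_-\to-\infty$ at
$S$. As $U_0^+\to T$, $\lambda_+\to0$ along $TS$ and $\lambda_-\to0$ along
$TH$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm-stab} allows $U_0^-$ to be slightly tilted, with
locally uniform constants. If the data are continuous at $O$, one may therefore
also take as background the straight configuration determined by $U^-(O)$ and
$\tw(0)$. By uniqueness, the solution is the same, and (iii)--(iv) describe it
at the vertex.
\end{remark}

\begin{remark}
By Theorem \ref{thm-non}(i), the main theorem of \cite{CCF1} does not extend to
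$T$, even for smooth compactly supported changes of the inclination. Straight
wedges show that $\sqrt\ve$ is optimal in Theorem \ref{thm-crit}. By Theorem
\ref{thm-non}(ii), one can neither take $\alpha=0$ in Theorem \ref{thm-stab}
nor drop convexity in Theorem \ref{thm-large}(ii).
\end{remark}

\section{Reduction to an Elliptic System in a Fixed Sector}

\subsection{Elliptic pairs}
Let $\JJ(a_1,a_2)=(a_2,-a_1)$, and let
$\{u,v\}=\partial_1u\,\partial_2v-\partial_2u\,\partial_1v$. We call
$u,v\in H^1_{\rm loc}$ an \emph{elliptic pair} with constant $\Lambda$ if
\begin{equation}\label{pair}
\nabla u=\JJ\bb\nabla v,\qquad |\bb|\le\Lambda,\qquad
\bb\mathbf e\cdot\mathbf e\ge\Lambda^{-1}|\mathbf e|^2\quad(\mathbf e\in\R^2),
\end{equation}
for a measurable, not necessarily symmetric, matrix $\bb$. Then
$\nabla\cdot(\bb\nabla v)=0$, and $\{u,v\}=\bb\nabla v\cdot\nabla v$ is
comparable to both $|\nabla u|^2$ and $|\nabla v|^2$. Thus $u+iv$ is
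quasiregular.

This notion is conformally invariant. The pair $(-v,u)$ is elliptic with matrix
$\bb^\top/\det\bb$. For a Lipschitz function $k$, the pair $(u-k(v),v)$ is
elliptic with matrix $\bb+k'(v)\JJ$. Combining these two operations, we see
that $(u,v-k(u))$ is elliptic as well.

\begin{lemma}\label{lem-pair}
Let $(u,v)$ be an elliptic pair in a rectangle $Q$, let $\Gamma$ be an open
side of $Q$, and let $Q'\Subset Q\cup\Gamma$ be a smaller rectangle.
\begin{enumerate}
\item[\rm(a)] If $v\in H^1(Q)$ and $v|_\Gamma\in C^\alpha$, then
\[
[u]_{C^{\alpha'}(Q')}+\|v\|_{C^{\alpha'}(Q')}
\le C\big(\|v\|_{L^2(Q)}+\|v\|_{C^\alpha(\Gamma)}\big),
\]
where $\alpha',C>0$ depend only on $\Lambda,\alpha,Q$, and $Q'$.
\item[\rm(b)] If $v$ is continuous on $Q\cup\Gamma$ and Lipschitz on $\Gamma$,
then $\nabla u,\nabla v\in L^2(Q')$.
\item[\rm(c)] If, in addition, $v|_\Gamma=0$ and
$\bb\in C^{j,\alpha'}(\overline Q)$ with $j\ge0$, then
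$\nabla u,\nabla v\in C^{j,\alpha'}(Q')$, with the corresponding Schauder
estimate.
\end{enumerate}
Parts {\rm(b)} and {\rm(c)} remain true if a term of class $C^{j,\alpha'}$ is
added to the equation in \eqref{pair}.
\end{lemma}

\begin{proof}
(a) Normalize the sum of the norms on the right to $1$. The bound for $v$ is
the boundary De Giorgi--Nash estimate \cite[Theorems 8.25 and 8.29]{GT}. On a
disc whose radius is comparable to its distance $d$ from $\Gamma$,
Caccioppoli's inequality gives
$\|\nabla u\|_{L^2}\le C\|\nabla v\|_{L^2}\le Cd^{\alpha'}$. The function $u$
also solves a uniformly elliptic equation. Hence, after decreasing $\alpha'$,
its $C^{\alpha'}$ seminorm on the concentric disc of half the radius is at most
$C$. Chaining such discs gives the claim.

(b) Let $v_0$ be a Lipschitz extension of $v|_\Gamma$, and let $\zeta$ be a
cutoff. Test the equation for $v$ with $\zeta^2(\pm(v-v_0)-\epsilon)_+$, which
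has compact support in $Q$, and let $\epsilon\to0$.

(c) This follows from \cite[Corollary 8.36]{GT} and the higher-order Schauder
estimates.
\end{proof}

We also need an identity in a strip $\Sigma=\R\times(0,\omega)$ with
coordinates $(t,s)$. Let $v\in H^1(\Sigma)$ vanish on the top side. Let
$\theta-\tw(t)\in H^1(\Sigma)$ vanish on the bottom side, where
$\partial_t\tw\in C_c^\infty(\R)$. Then
\begin{equation}\label{jac}
\int_\Sigma\{v,\theta\}\,dt\,ds=\int_\R v(t,0)\,\partial_t\tw\,dt .
\end{equation}
Indeed, $\int\{v,\theta-\tw\}=0$ by Stokes' theorem and density, and
$\{v,\tw\}=-v_s\,\partial_t\tw$. If $v$ has bounded support, it suffices that
$\theta\in H^1_{\rm loc}(\overline\Sigma)$.

\subsection{Lagrangian coordinates}
Let $\partial_\tau$ and $\partial_n$ be the derivatives in the directions
$\boldsymbol\tau=(\cos\theta,\sin\theta)$ and
$\mathbf n=(-\sin\theta,\cos\theta)$. Regard $\rho$ and $q$ as functions of
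$(p,A,B)$. Then
\begin{equation}\label{flux}
\frac{\partial(\rho q)}{\partial p}=-\frac{1-M^2}q,\qquad
\rho q\,\frac{\partial(\rho q)}{\partial A}
=-\frac{\rho^2}{\gamma A}\Big(q^2+\frac{c^2}{\gamma-1}\Big).
\end{equation}
For $C^1$ flows with $q>0$, system \eqref{euler} is equivalent to
\begin{equation}\label{natural}
\partial_\tau A=\partial_\tau B=0,\qquad
\partial_np=-\rho q^2\,\partial_\tau\theta,\qquad
(1-M^2)\,\partial_\tau p=\rho q^2\,\partial_n\theta .
\end{equation}

For a regular solution, let $\psi$ be the stream function, with
$\nabla\psi=\rho q\,\mathbf n$ and $\psi=0$ on the wall. Along $\cS$,
\begin{equation}\label{mass}
\frac{d\psi}{dx_1}=m:=\rho(u_1\chi'-u_2)=\mathsf m(p,U^-),\qquad
\mathsf m:=\rho^-(u_1^-\kappa-u_2^-)>0 .
\end{equation}
Define $\xi=(\xi_1,\xi_2)$ by $\xi_1=x_1$ and $\int_0^{\xi_2}m=\psi(\xx)$. Thus
the streamline through $\xx$ crosses $\cS$ at abscissa $\xi_2$, and $\Omega$
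becomes the sector $K=\{0<\xi_2<\xi_1\}$. We have
\[
\begin{pmatrix}\partial_\tau\\ \partial_n\end{pmatrix}=\mathbf F\nabla_\xi,\qquad
\mathbf F=\begin{pmatrix}\cos\theta&0\\-\sin\theta&\rho q/m(\xi_2)\end{pmatrix}.
\]
Since $\mathbf F\JJ\mathbf F^\top=(\det\mathbf F)\JJ$, the last two equations
in \eqref{natural} become
\begin{equation}\label{system}
\nabla_\xi p=\JJ\ba\nabla_\xi\theta\quad\text{in }K,\qquad
\ba=\frac{\rho q^2}{\det\mathbf F}\,\mathbf F^\top
\begin{pmatrix}1&0\\0&(1-M^2)^{-1}\end{pmatrix}\mathbf F .
\end{equation}
Write $\varpi(x_1)$ and $V(x_1)=U^-(x_1,\chi(x_1))$ for the downstream pressure
and the upstream state on the shock. The remaining conditions are
\begin{gather}
\theta=\tw\ \text{ on }\{\xi_2=0\},\qquad
\theta=\Theta(p,V)\ \text{ on }\{\xi_2=\xi_1\},\label{bc}\\
\chi'=\kappa(\varpi,V),\quad\chi(0)=0,\qquad
(A,B,m)=\big(\sA(\varpi,V),B(V),\mathsf m(\varpi,V)\big)(\xi_2).\label{closure}
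\end{gather}
We call a solution of \eqref{system} \emph{nondegenerate} if $A,B,m,M,1-M$, and
$\cos\theta$ lie between positive constants. Then $(p,\theta)$ is an elliptic
pair.

\begin{lemma}\label{lem-back}
Let $W\in H^1_{\rm loc}(K)$ be a nondegenerate solution of
\eqref{system}--\eqref{closure} that is locally H\"older continuous on
$\overline K\setminus\{0\}$. Then it defines a regular solution, and
$\xi\mapsto\xx$ is bi-Lipschitz. If $U^-$ is constant, then
$U\in C^\infty(\Omega\cup\cS)$.
\end{lemma}

\begin{proof}
For some $\alpha'>0$, $\ba$ is locally $C^{\alpha'}$ away from the wall, and
$V$ is locally $C^{1,\alpha'}$. Near the diagonal,
$(p,\theta-\Theta(p,V(\xi_2)))$ satisfies \eqref{pair} with a $C^{\alpha'}$
matrix and an added $C^{\alpha'}$ term. Its second component vanishes on the
diagonal. By Lemma \ref{lem-pair}(b)--(c) and the interior estimates, $W$ is
locally $C^{1,\alpha'}$ in $K$ up to the diagonal, and hence so are $A,B$, and
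$m$. If $U^-$ is constant, this argument can be iterated.

By \eqref{flux}, the last equation in \eqref{natural} says that the form
\[
d\phi=\tan\theta\,d\xi_1+\frac m{\rho u_1}\,d\xi_2
\]
is closed. Take $\phi(0)=0$ and $\xx=(\xi_1,\phi(\xi))$. This map is
bi-Lipschitz by nondegeneracy, and it transforms \eqref{system} into
\eqref{natural}. By \eqref{bc}, $\phi(\xi_1,0)=b(\xi_1)$. The image of the
diagonal has slope $\tan\theta+m/(\rho u_1)$, which equals $\chi'$ by
\eqref{mass} and \eqref{closure}.
\end{proof}

\section{A Linear Problem in a Strip}

Let $\Sigma=\{z=t+is:0<s<\omega\}$ and $d(z)=\min\{s,\omega-s\}$. Let $D_z$ be
the disc with center $z$ and radius $d(z)/2$, and let $r=2/(1-\alpha)$. Define
Banach spaces $Y_\lambda,X_\lambda$ on $\Sigma$ and $Z_\lambda$ on $\R$ by the
norms
\begin{gather*}
\|g\|_{Y_\lambda}=\sup_{z\in\Sigma}e^{-\lambda t}\|g\|_{L^r(D_z)},\qquad
\|f\|_{X_\lambda}=\sup_\Sigma e^{-\lambda t}|f|+\|\nabla f\|_{Y_\lambda},\\
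\|g\|_{Z_\lambda}=\sup_te^{-\lambda t}\|g\|_{C^\alpha[t,t+1]} .
\end{gather*}
The reason for this choice is that $Y_\lambda$ is preserved under
multiplication by bounded functions, while $X_\lambda$ has traces in
$Z_\lambda$. To see the latter, note that
\begin{equation}\label{morrey}
\int_{\Sigma\cap\{|z'-z|<\varrho\}}|g|
\le Ce^{\lambda t}\varrho^{1+\alpha}\|g\|_{Y_\lambda}
\qquad(z\in\overline\Sigma,\ \varrho\le1).
\end{equation}
For $\varrho\le d(z)/2$, this is H\"older's inequality. Otherwise, cover the
set by $O(2^j\varrho)$ discs $D_{z'}$ of radius about $2^{-j}$, for each $j$
with $2^{-j}\le C\varrho$. Each contributes at most
$C2^{-j(1+\alpha)}e^{\lambda t}\|g\|_{Y_\lambda}$, and summation gives
\eqref{morrey}. By Morrey's lemma \cite[Theorem 7.19]{GT},
\begin{equation}\label{embed}
[f]_{C^\alpha([t,t+1]\times[0,\omega])}\le Ce^{\lambda t}\|\nabla f\|_{Y_\lambda}.
\end{equation}

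\begin{lemma}\label{lem-dir}
Let $|\mu|<\pi/\omega$, $g\in Y_\mu$, and $g_0,g_1\in Z_\mu$. The problem
\[
\dbar h=g\ \text{ in }\Sigma,\qquad \Im h(t)=g_0(t),\qquad \Im h(t+i\omega)=g_1(t)
\]
has a solution with
\[
\sup e^{-\mu t}|\Im h|+\|\nabla h\|_{Y_\mu}
\le C\big(\|g\|_{Y_\mu}+\|g_0\|_{Z_\mu}+\|g_1\|_{Z_\mu}\big).
\]
Any solution that is continuous on $\overline\Sigma$ and satisfies
$\Im h=O(e^{\mu'|t|})$ for some $\mu'<\pi/\omega$ differs from it by a real
constant.
\end{lemma}

\begin{proof}
First let the data be supported in $|t|\le1$ and have norm at most $1$. Extend
$g$ by zero, and put $h_0=g*\frac{e^{-z^2}}{\pi z}$, so that $\dbar h_0=g$. By
\eqref{morrey} and a dyadic decomposition of the kernel, the $C^\alpha$ norm of
$h_0$ on $[t,t+1]\times[0,\omega]$ is at most $Ce^{-\pi|t|/\omega}$. The
interior Calder\'on--Zygmund estimate then gives
\[
\|\nabla h_0\|_{L^r(D_z)}
\le C\Big(\|g\|_{L^r(\frac32D_z)}+d(z)^{-\alpha}\osc_{\frac32D_z}h_0\Big)
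\le Ce^{-\pi|t|/\omega}.
\]
Let $h_1$ be holomorphic, with $\Im h_1$ the Poisson integral of the boundary
values $g_j-\Im h_0$. The Poisson kernel of $\Sigma$ decays like
$e^{-\pi|t|/\omega}$, and these boundary values have Gaussian decay. Hence
$\Im h_1$ obeys the same $C^\alpha$ bound as $h_0$, and
$|h_1'|\le Cd^{\alpha-1}e^{-\pi|t|/\omega}$. Thus $h=h_0+h_1$ is a solution with
\[
|\Im h(z)|+\|\nabla h\|_{L^r(D_z)}\le Ce^{-\pi|t|/\omega}.
\]

For general data, use a partition of unity in $t$, normalize each piece by
$\Re h(i\omega/2)=0$, and note that
$\sum_{j\in\mathbb Z}e^{\mu j}e^{-\pi|t-j|/\omega}\le Ce^{\mu t}$. The last
assertion is the Phragm\'en--Lindel\"of principle for harmonic functions.
\end{proof}

\begin{lemma}\label{lem-obl}
Let $\lambda\in(\lambda_-,\lambda_+)$, $g\in Y_\lambda$, and
$g_0,g_1\in Z_\lambda$. The problem
\begin{equation}\label{linear}
\dbar f=g,\qquad \Im f(t)=g_0(t),\qquad
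\Im\big(e^{-i\varphi}f(t+i\omega)\big)=g_1(t)
\end{equation}
has a unique solution in $X_\lambda$, whose norm is at most $C_\lambda$ times
that of the data. If the data belong to the spaces for two such exponents, the
two solutions agree.
\end{lemma}

\begin{proof}
Since $\lambda_+\omega=\varphi$, the substitution $h=e^{-\lambda_+z}f$ leads to
Lemma \ref{lem-dir} with $\mu=\lambda-\lambda_+\in(-\pi/\omega,0)$. By
\eqref{embed}, $h$ tends to a real constant as $t\to+\infty$. After subtracting
this constant, we have $|h|\le Ce^{\mu t}$ for all $t$, by summing the
oscillations. The difference of two solutions gives a constant $h$ that tends
to $0$.
\end{proof}

\section{Stability and Optimal Rates Away from the Critical Angle}

We prove Theorem \ref{thm-stab} in five steps.

\medskip
\noindent{\bf 1.} \emph{Normalization.} For the background flow, $\xx$ is a
linear function $\xx_0(\xi)$. Let $\boldsymbol\tau_0,\mathbf n_0$ be the
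background frame, and set
\[
z=\log\big(\xx_0(\xi)\cdot\boldsymbol\tau_0+ik_0\,\xx_0(\xi)\cdot\mathbf n_0\big),
\qquad
f=\frac{k_0\,(p-p_0)}{\gamma p_0(M_0^+)^2}+i(\theta-\theta_0).
\]
Then $K$ becomes the strip of \S4. The coordinate $\xi_1$ is comparable to
$e^t$, and $\xi_2$ is a constant multiple of $e^t\sin s$. Since
$\rho q^2=\gamma pM^2$, system \eqref{natural} with background coefficients is
$\dbar f=0$. Hence \eqref{system}--\eqref{bc} is problem \eqref{linear} with
\begin{equation}\label{data}
g=\cN\nabla f,\qquad g_0=\tw-\theta_0,\qquad
g_1=\cos\varphi\,\big(\Theta(\varpi,V)-\theta_0-\Theta'(p_0)(\varpi-p_0)\big).
\end{equation}
Here the real-linear map $\cN$ depends smoothly on $s,f(z),\varpi(\xi_2)$, and
$V(\xi_2)$, and
\begin{equation}\label{Nbound}
|\cN|\le C\big(|f(z)|+|\varpi(\xi_2)-p_0|+|V(\xi_2)-U_0^-|\big).
\end{equation}

\noindent{\bf 2.} \emph{Contraction.} Let $\|f\|_{X_0}\le\delta_1$ with
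$\delta_1$ small. The trace of $f$ determines $\varpi$. Since
$|\nabla U^-|\le C\cE_0/x_1$, the map
\[
\varsigma\mapsto\kappa\Big(\varpi(x_1),\,U^-\big(x_1,{\textstyle\int_0^{x_1}}\varsigma\big)\Big)
\]
is a contraction of the set of continuous functions with
$|\varsigma-\kappa_0|\le\eta/2$. Its fixed point $\chi'$ determines $V$. For
two functions $f,\tilde f$ and two sets of data,
$\|\chi'-\tilde\chi'\|_\infty\le C(\|f-\tilde f\|_\infty+\Delta)$. The bounds
on $\nabla U^-$ and $\nabla^2U^-$ then give
\[
\|V-U_0^-\|_{1;\lambda}\le C\cE_\lambda,\qquad
\|V-\tilde V\|_{1;0}\le C\ve_0\|f-\tilde f\|_\infty+C\Delta .
\]

Let $\mathcal Qf$ solve \eqref{linear} with the data \eqref{data}. The function
$g_1$ of $(\varpi,V)$ vanishes at the background together with its
$\varpi$--derivative. Therefore \eqref{embed}, \eqref{Nbound}, and Lemma
\ref{lem-obl} imply
\begin{align}
\|\mathcal Qf\|_{X_\lambda}
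&\le C_\lambda(\|f\|_{X_0}+\cE_0)\|f\|_{X_\lambda}+C_\lambda\cE_\lambda
\qquad(\lambda_-<\lambda<\lambda_+),\label{tame}\\
\|\mathcal Qf-\tilde{\mathcal Q}\tilde f\|_{X_0}
&\le C(\delta_1+\ve_0)\|f-\tilde f\|_{X_0}+C\Delta.\label{contr}
\end{align}
Only the supremum norms of $\cN$ and $\cN-\tilde\cN$ are used here.

Choose $\delta_1$ and then $\ve_0$ small. Then $\mathcal Q$ has a unique fixed
point $f$ in the ball of radius $\delta_1$, and the iterates starting from $0$
satisfy $\|f_n\|_{X_0}\le C\cE_0$. Lemma \ref{lem-back} gives the existence
part of (i), and \eqref{contr} gives (ii). If $\cE_0\le\ve_\lambda$, then
\eqref{tame} gives
$\|f_{n+1}\|_{X_\lambda}\le\frac12\|f_n\|_{X_\lambda}+C_\lambda\cE_\lambda$.
Hence
\begin{equation}\label{weighted}
\|f\|_{X_\lambda}\le2C_\lambda\cE_\lambda,
\end{equation}
which proves (iii).

\medskip
\noindent{\bf 3.} \emph{Uniqueness.} Let $f$ come from a solution in the class
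described in (i), and set $\epsilon=\delta_0+\ve_0$. Then
$|f|+|\cN|\le C\epsilon$. Apply the inequality
$\|\nabla F\|_{L^r}\le C\|\dbar F\|_{L^r}$ to a cutoff of $f-f(z)$, and absorb
the term containing $\cN$. This gives
\[
\|\nabla f\|_{L^r(D_z)}\le Cd(z)^{-\alpha}\osc_{\frac32D_z}f .
\]
Thus $\zeta f\in X_0$ for every translate $\zeta$ of a fixed cutoff in $t$.

Now $\dbar(\zeta f)=\cN\nabla(\zeta f)+O(\epsilon)$. On the top side,
$|g_1(t)-g_1(t')|\le C\epsilon(|f(t+i\omega)-f(t'+i\omega)|+|t-t'|)$, so that
$\|\zeta g_1\|_{Z_0}\le C\epsilon(\|\zeta f\|_{X_0}+1)$. Lemma \ref{lem-obl}
yields $\|\zeta f\|_{X_0}\le C\epsilon(\|\zeta f\|_{X_0}+1)$. For small
$\epsilon$, we obtain $\|f\|_{X_0}\le C\epsilon\le\delta_1$. Hence $f$ and
$\chi'$ are the fixed points of Step 2.

\medskip
\noindent{\bf 4.} \emph{The limiting exponents.} Let
$\nu=\frac13\min\{\alpha,\lambda_+,-\lambda_-\}$. Decrease $\ve_0$ so that
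\eqref{weighted} holds for the exponents $\pm2\nu$, $\lambda_-+\nu$, and
$\lambda_+-\nu$.

Suppose that $\cE:=\cE_0+\cE_\lambda<\infty$, where $\lambda=\lambda_--\mu$. We
may assume $0<\mu\le\nu$. The norms of the data with intermediate exponents are
at most $\cE$. By \eqref{Nbound} and \eqref{weighted},
\[
|\cN|\le C\cE\,\xi_2^{-2\nu}\le C\cE\,e^{-2\nu t}d^{-2\nu}.
\]
Let primes denote the spaces of \S4 with $\alpha$ replaced by $\alpha-2\nu$.
H\"older's inequality gives $\|g\|_{L^{r'}(D_z)}\le Cd^{2\nu}\|g\|_{L^r(D_z)}$.
Using \eqref{weighted} with exponent $\lambda_-+\nu$, we find that
$h=e^{-\lambda_-z}f$ satisfies
\begin{equation}\label{hbound}
|h|\le C\cE e^{\nu t},\qquad
\|\dbar h\|_{Y'_{-\nu}}+\|\dbar h\|_{Y'_\nu}\le C\cE^2 .
\end{equation}
Since $\lambda_-\omega=\varphi-\pi$, the boundary values of $\Im h$ are
$e^{-\lambda_-t}g_0$ and $-e^{-\lambda_-t}g_1$. They belong to $Z'_{-\mu}$,
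because $g_1$ is a combination of $(\varpi-p_0)^2$ and $V-U_0^-$ with
coefficients in $Z_0$. By Lemma \ref{lem-dir}, $\nabla h\in Y'_{-\mu}$, and $h$
tends to a real constant $a$ as $t\to+\infty$. In particular, $h$ is bounded.
This is the first assertion of (iv).

For the second, take $h=e^{-\lambda_+z}f$. Use \eqref{weighted} with exponents
$\lambda_+-\nu$ and $2\nu$, so that $|\cN|\le C\cE e^{2\nu t}$, and exchange the
two ends of the strip.

\medskip
\noindent{\bf 5.} \emph{Optimality.} The definition of $\dbar$ gives
\begin{equation}\label{mean}
\frac d{dt}\int_0^\omega\Re h\,ds
=\Im h(t+i\omega)-\Im h(t)+2\int_0^\omega\Re\dbar h\,ds .
\end{equation}
In the situation of (v), $\cE\le C\ve$ and $|g_1|\le C|f|^2$. Take
$h=e^{-\lambda_-z}f$. By \eqref{weighted}, \eqref{hbound}, and \eqref{morrey},
the first and last terms on the right of \eqref{mean} have integrals
$O(\ve^2e^{-\nu|t|})$ over $[t,t+1]$. Integrating over $\R$, we obtain
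\[
\omega a=-\ve\int_\R e^{-\lambda_-t}\,\mathsf g(e^t\cos\theta_0)\,dt+O(\ve^2)\ne0 .
\]
Thus $|f|=(|a|+o(1))e^{\lambda_-t}$ as $t\to+\infty$. The same computation with
$\lambda_+$ gives the statement at the vertex. This completes the proof of
Theorem \ref{thm-stab}.

\section{Approximate Solutions and the Critical Angle}

From now on, $U^-=U_0^-$. We identify $K$ with $\Sigma=\R\times(0,\frac\pi4)$
by $\xi_1+i\xi_2=e^{t+is}$. The wall is the bottom side, and the shock is the
top side.

\subsection{The approximate problem}
Fix a branch $P$ and a compact interval $I$ in the interior of its domain.
Write $P(I)=[p_1,p_2]$. Call $\tw$ \emph{admissible} if it is smooth, takes
values in $I$, and is constant near $0$ and near $\infty$.

Fix a smooth nondecreasing function $\zeta_0$ that equals $0$ on $[0,1]$ and
$1$ on $[2,\infty)$. For $\delta>0$, we replace \eqref{closure} by
\begin{equation}\label{reg}
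\begin{gathered}
A=\sA(\varpi_\delta(\xi_2)),\qquad m=\mathsf m(\varpi_\delta(\xi_2)),\qquad B=B(U_0^-),\\
\varpi_\delta=\varpi_0+\zeta_0(\cdot/\delta)(\varpi-\varpi_0),\qquad
\varpi_0=P(\tw(0)).
\end{gathered}
\end{equation}
This removes the vorticity from a thin layer along the wall. An
\emph{approximate solution} is a nondegenerate solution of \eqref{system} and
\eqref{reg}, locally H\"older continuous on $\overline\Sigma$, such that
$\theta\in I$ and
\begin{equation}\label{approx}
\theta-\tw=0\ \text{ on the bottom},\qquad w:=p-P(\theta)=0\ \text{ on the top},
\end{equation}
where both functions lie in $H^1(\Sigma)$ and tend to $0$ as $|t|\to\infty$.

The proof of Lemma \ref{lem-back} applies to it. It gives a smooth Euler flow
between the wall and a curve $x_2=\chi(x_1)$ with
$\chi'=\tan\theta+m/(\rho u_1)$, on which \eqref{RH} holds for
$x_1\ge2\delta$.

\begin{lemma}\label{lem-degree}
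Let $\tw$ be admissible, and let $\tw^\sigma=\tw(0)+\sigma(\tw-\tw(0))$. Let
$0<M_1<\sM(p_2,p_2)$ and $\sM(p_1,p_1)<M_2<1$. Suppose that, for all
$\sigma\in[0,1]$, every approximate solution for $\tw^\sigma$ with
$M_1\le M\le M_2$ satisfies $M_1<\inf M\le\sup M<M_2$. Then there is an
approximate solution for $\tw$ with $M_1<M<M_2$.
\end{lemma}

\begin{proof}
We work in the Banach space of bounded continuous maps
$W:\overline\Sigma\to\R^2$. Given $W$, compute $\varpi_\delta$ from the trace
of $p$ projected onto $[p_1,p_2]$. Let $\mathcal O$ be the bounded open set
defined by
\[
\sup|\theta|<\tfrac\pi2,\qquad\inf p>0,\qquad
M_1^2<\inf\sM^2(p,\varpi_\delta)\le\sup\sM^2(p,\varpi_\delta)<M_2^2 .
\]
For $W\in\overline{\mathcal O}$, project $\theta$ onto $I$ and form
$\bb=\ba+P'(\theta)\JJ$, with $\ba$ written in the strip coordinates. These
matrices are uniformly elliptic and depend continuously on $W$ in $L^\infty$.

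Let $\mathcal H$ be the space of $H^1(\Sigma)$ functions vanishing on the
bottom. By the Poincar\'e inequality and the Lax--Milgram theorem, there is a
unique $\hat\theta\in\tw^\sigma+\mathcal H$ such that
\[
\int_\Sigma\bb\nabla\hat\theta\cdot\nabla v=0\qquad\text{for all }v\in\mathcal H .
\]
Testing with truncations of $\hat\theta$ shows that $\hat\theta\in I$. The
field $\bb\nabla\hat\theta$, extended by zero above the top, is divergence
free. Hence there is $\hat w\in H^1(\Sigma)$, vanishing on the top, with
$\nabla\hat w=\JJ\bb\nabla\hat\theta$. Define
\[
\mathcal T_\sigma W=(\hat w+P(\hat\theta),\hat\theta).
\]

Let $\mathcal D(t_0)=\int_{|t|>t_0}|\nabla\hat\theta|^2$. For large $t_0$,
testing with a cutoff times $\hat\theta-\tw^\sigma$ gives
$\mathcal D(t_0+1)\le C(\mathcal D(t_0)-\mathcal D(t_0+1))$, so $\mathcal D$
decays exponentially. Apply Lemma \ref{lem-pair}(a) to
$(\hat w,\hat\theta-{\rm const})$ at the bottom and to $(-\hat\theta,\hat w)$
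at the top. We find that $\hat w$ and $\hat\theta-\tw^\sigma$ are H\"older
continuous and tend to $0$ at both ends, uniformly in $(\sigma,W)$. Thus
$\mathcal T$ has precompact range. It is also continuous, since $\hat w$ and
$\hat\theta-\tw^\sigma$ depend continuously on $(\sigma,W)$ in $H^1$.

At a fixed point, both projections are inactive, and
$\nabla p=\JJ\bb\nabla\theta+P'(\theta)\nabla\theta=\JJ\ba\nabla\theta$. So
fixed points are approximate solutions, and by hypothesis none lies on
$\partial\mathcal O$. The map $\mathcal T_0$ is constant, with value
$(\varpi_0,\tw(0))\in\mathcal O$. The Leray--Schauder degree of
${\rm id}-\mathcal T_1$ in $\mathcal O$ is therefore $1$.
\end{proof}

\subsection{Passage to the limit}\label{sec-limit}
Given a general $\tw$ with values in the domain of $P$, we define admissible
functions $\tw^n$ as follows. Freeze $\tw$ outside $|t|\le n$, mollify in $t$
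at scale $\frac1n$, and take the convex combination with $\frac12(\ts+\tc)$
that gives weight $\frac1n$ to this constant. These operations preserve
monotonicity and do not increase H\"older or Lipschitz seminorms in $t$. We
take $\delta_n=\frac1n$, and let $I$ be the range of $\tw^n$.

The estimates in the proof of Lemma \ref{lem-degree} degenerate near $\tc$,
where $P'$ is unbounded. However, $\Theta'$ is bounded. Fix
$\bar p\in[p_T,p_H)$ such that $p_2\le\bar p$ for all large $n$. If
$\hat\Theta$ is a Lipschitz function equal to $\Theta$ on $[p_1,p_2]$, then
\begin{equation}\label{shear}
(p,\vartheta),\qquad\vartheta:=\theta-\hat\Theta(p),
\end{equation}
is an elliptic pair, and $\vartheta=0$ on the top.

Suppose now that $\|\tw\|_{\alpha;0}<\infty$, and that there are approximate
solutions $W_n$ for $(\tw^n,\delta_n)$ with $M_1\le M\le M_2$, where
$0<M_1<M_2<1$ do not depend on $n$. Apply Lemma \ref{lem-pair}(a) to
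\eqref{shear} at the top and to $(p,\theta)$ at the bottom. It shows that the
$W_n$ are uniformly H\"older continuous. A subsequence converges locally
uniformly on $\overline\Sigma$ and, by Caccioppoli's inequality, weakly in
$H^1_{\rm loc}(\Sigma)$. The coefficients converge locally uniformly in
$\Sigma$. Hence the limit solves \eqref{system}--\eqref{closure}, with
$p=P(\theta)$ on the top. By Lemma \ref{lem-back}, it is a regular solution.

\subsection{Proof of Theorem \ref{thm-crit}}
We may assume $\ve>0$. Fix $\bar p\in(p_T,p_H)$ and
$0<M_1<\sM(p_T,p_T)<M_2<1$. For large $n$,
$\|(\tw^n)^\sigma-\tc\|_{\alpha;0}\le C\ve$. Since $\Theta''(p_T)<0$, the
interval $[p_1,p_2]$ lies within $C\sqrt\ve$ of $p_T$.

Consider an approximate solution with $M_1\le M\le M_2$. Choose $\hat\Theta$ to
be constant on each side of $[p_1,p_2]$. Then $\theta$ and $\hat\Theta(p)$ both
lie in $I$, so $|\vartheta|+|\theta-\tc|\le C\ve$. Apply Lemma
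\ref{lem-pair}(a) to $(p,\vartheta)$ at the top and to $(p,\theta-\tc)$ at the
bottom. The oscillation of $p$ on each cross-section of $\Sigma$ is then at
most $C\ve$. Thus $|p-p_T|\le C\sqrt\ve$ everywhere, and
$|M-\sM(p_T,p_T)|\le C\sqrt\ve$, with $C$ independent of $n,\sigma$, and $\ve$.
For small $\ve$, the hypothesis of Lemma \ref{lem-degree} holds, and
\S\ref{sec-limit} completes the proof.

\section{Global Solutions Past Large Wedges}

\subsection{A priori estimates}

\begin{lemma}\label{lem-apriori}
Let $\tw$ be admissible and nondecreasing, with $x_1\tw'\le L$ and with $\tw'=0$
for $x_1\ge R_0$. Let $p_2\le\bar p<p_H$. Every approximate solution has the
following properties.
\begin{enumerate}
\item[\rm(a)] $p\ge p_1$, $M\le\sM(p_1,p_1)$, and $\theta$ is nondecreasing
along the shock.
\item[\rm(b)] With $C$ depending only on $\gamma,U_0^-$, and $\bar p$,
\begin{equation}\label{energy}
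0\le\chi'\le C,\qquad\chi-b\ge\frac{x_1}C,\qquad
\int_\Omega\big((1-M^2)|\nabla p|^2+q^2|\nabla\theta|^2\big)\,d\xx\le C .
\end{equation}
\item[\rm(c)] $M\ge M_*>0$. For the weak branch, $M_*$ depends only on
$\gamma,U_0^-,\bar p,L$, and a positive lower bound for $p_1-p_S$. For the
strong branch, it depends also on $\delta$ and $R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The proof has six steps. In Steps 3--6, the constants may depend on the
quantities listed in (c), but never on $\inf M$.

\medskip
\noindent{\bf 1.} \emph{Subsonicity and monotonicity.} Take $v=\min\{w,0\}$ in
\eqref{jac}, with $w$ as in \eqref{approx}. The right-hand side is nonpositive.
The left-hand side is at least a positive multiple of $\int|\nabla v|^2$,
because $(w,\theta)$ is an elliptic pair. Hence $w\ge0$. Therefore
$p\ge P(\theta)\ge p_1$, and $M\le\sM(p_1,p_1)$ by \eqref{mach}.

On the top, $w_t=0$ and $w_s\le0$. There $-w_s\theta_t=\{w,\theta\}$ is
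positive unless $\nabla\theta=0$. Thus $\theta_t\ge0$, which proves (a). Since
$\varpi=P(\theta)$ and $\varpi(0+)=\varpi_0$, the functions $\varpi$,
$\varpi_\delta$, and $A$ are nondecreasing for the weak branch and
nonincreasing for the strong branch.

\medskip
\noindent{\bf 2.} \emph{Geometry and energy.} Since $\sM^2>0$, we have
$p_S\le p\le C$, and hence $|\nabla\psi|=\rho q\le C$. Also $1/C\le m\le C$, so
$\psi$ is comparable to $x_1$ on the shock. This gives $\chi-b\ge x_1/C$. On
the shock, $M\ge\sM(\bar p,\bar p)$, which bounds $\chi'$.

Now take $v=w$ in \eqref{jac}. The integral of a Jacobian does not depend on
the coordinates, so
\[
\int_\Omega\{p,\theta\}\,d\xx=\int_\Sigma\{w,\theta\}\,dt\,ds\le\tc\sup p\le C .
\]
By \eqref{natural}, in the $\xx$--coordinates,
\begin{equation}\label{jacx}
\{p,\theta\}=\frac{(1-M^2)(\partial_\tau p)^2+(\partial_np)^2}{\rho q^2}
=\rho q^2\Big((\partial_\tau\theta)^2+\frac{(\partial_n\theta)^2}{1-M^2}\Big).
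\end{equation}
This proves (b).

\medskip
\noindent{\bf 3.} \emph{No stagnation near the shock or far downstream.} By (a)
and (b), $\int_\Omega|\nabla p|^2\le C$. Fix $p_*>\bar p$ with
$\sM^2(p_*,\bar p)>0$. Wherever $p\le p_*$, we have $M\ge\sM(p_*,\bar p)$.

Let $G$ be a component of $\{p>p_*\}$ in $\overline\Sigma$. It is bounded and
does not meet the top. If it did not meet the support of $\tw'$ on the bottom,
then \eqref{jac} with $v=(p-p_*)\mathbf 1_G$ would give $v=0$. Hence every
point where $p>p_*$ is joined to the curved part of the wall by a path on which
$p>p_*$.

We now use the Courant--Lebesgue argument. The shock point $(R,\chi(R))$ has
distance at least $R/C$ from the wall. Suppose that $p>p_*$ at a point at
distance $\epsilon R$ from it. Consider a circle about the shock point with
radius $\varrho\in(\epsilon R,R/C)$. It contains an arc in $\Omega$ that joins
the above path to the shock, where $p\le\bar p$. The integral of $|\nabla p|^2$
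over this arc is at least $(p_*-\bar p)^2/(2\pi\varrho)$. Integrating in
$\varrho$, we obtain $\log\frac1{C\epsilon}\le C$. Thus, for some
$\epsilon_1\ge1/C$,
\begin{equation}\label{near}
p\le p_*\qquad\text{in }\ \Omega_1:=\{\xx\in\Omega:\chi(x_1)-x_2\le\epsilon_1x_1\}.
\end{equation}

Similarly, suppose that $p>p_*$ at a point with abscissa $R>R_0$. Then
$\int|\nabla p|^2dx_2\ge1/(Cx_1)$ on each vertical section of $\Omega$ with
$R_0<x_1<R$. Hence
\begin{equation}\label{far}
p\le p_*\qquad\text{for }x_1\ge R_1:=CR_0 .
\end{equation}

\noindent{\bf 4.} \emph{Derivatives of the entropy.} In $\Omega_1$, the Mach
number stays away from $0$ and $1$, and
$\partial\xi_2/\partial x_2=\rho u_1/m\ge1/C$. So \eqref{system} is uniformly
elliptic in a substrip of fixed width along the top. In \eqref{shear}, take a
fixed $\hat\Theta\in C_c^\infty(\R)$ equal to $\Theta$ on $[p_S,\bar p]$. Lemma
\ref{lem-pair}(a) bounds $W$ in $C^{\alpha'}$ on a narrower substrip, uniformly
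in $t$.

A bound for $W$ in $C^{j,\alpha'}$ on such a substrip gives one for
$\varpi_\delta(\xi_2)$, independently of $\delta$, and hence one for the
coefficients. Lemma \ref{lem-pair}(c) then bounds $W$ in $C^{j+1,\alpha'}$ on a
narrower substrip. After two iterations, with $A$ regarded as a function of
$\psi$, we have
\begin{equation}\label{entropy}
\psi|A'(\psi)|+\psi^2|A''(\psi)|\le C\qquad\text{for all }\psi>0 .
\end{equation}

\noindent{\bf 5.} \emph{Linear growth of $\psi$.} We have
$\nabla^2\psi(\boldsymbol\tau,\boldsymbol\tau)=-\rho q\,\partial_\tau\theta$
and $\nabla^2\psi(\mathbf n,\mathbf n)=\partial_n(\rho q)$. Hence \eqref{flux}
and \eqref{natural} give
\[
\mathcal L\psi:=\sum_{i,j}\Big(\delta_{ij}-\frac{u_iu_j}{c^2}\Big)\psi_{x_ix_j}
=-\frac{\rho^2}{\gamma A}\Big(q^2+\frac{c^2}{\gamma-1}\Big)A'(\psi).
\]
By (a), $\mathcal L$ is uniformly elliptic, however small $q$ is.

For the weak branch, $A'\ge0$ by Step 1, so $\mathcal L\psi\le0$. In this case,
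let $R>0$ be arbitrary. For the strong branch, $A'=0$ for $\psi\le\delta/C$, so
\eqref{entropy} gives $\mathcal L\psi\le C\delta^{-2}\psi$. In this case, let
$R\le R_1$, which suffices by \eqref{far}. In both cases, after replacing
$\psi$ by $R^{-1}\psi(R\,\cdot)$, we have $\mathcal L\psi\le C\psi$. We claim
that, with $y=x_2-b(x_1)$,
\begin{equation}\label{hopf}
y/C_1\le\psi\le C_1y\qquad\text{on }\Omega\cap\{x_1=1\}.
\end{equation}

The upper bound follows from Step 2. For the lower bound, fix a small radius
$\varrho\ge1/C$ with two properties in $\{\frac12<x_1<2\}$: discs of radius
$\varrho$ tangent to the wall from above lie in $\Omega$, and $\psi\ge1/C$
within distance $2\varrho$ of the shock. The first uses the curvature bound
$L$.

Let a disc with center $\xx'$ and radius $\varrho$ lie in this part of
$\Omega$. For large $N$, the Hopf barrier
$e^{-N|\xx-\xx'|^2}-e^{-N\varrho^2}$ is a subsolution for $\mathcal L-C$ in the
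annulus $\varrho/2<|\xx-\xx'|<\varrho$. Thus, in the disc,
\[
\psi(\xx)\ge C^{-1}(\varrho-|\xx-\xx'|)\inf_{|\xx''-\xx'|\le\varrho/2}\psi(\xx'').
\]
Any such disc can be slid vertically upward inside $\Omega$ until it touches
the shock, where $\psi\ge1/C$ on it. Sliding it back in steps of length at most
$\varrho/4$ shows that the infimum is at least $1/C$. Every point of
$\Omega\cap\{x_1=1\}$ is within $\varrho$ of the shock, or is the center of
such a disc, or lies on the radius leading to the contact point of a disc
tangent to the wall. This proves \eqref{hopf}.

\medskip
\noindent{\bf 6.} \emph{No stagnation.} The equation for $\psi$ can also be
written as
\[
\nabla\cdot\Big(\frac{\nabla\psi}\rho\Big)=-\frac{\rho^\gamma A'(\psi)}{\gamma-1},
\qquad
\frac{|\nabla\psi|^2}{2\rho^2}+\frac{\gamma A\rho^{\gamma-1}}{\gamma-1}=B .
\]
By (a), the second relation defines $\rho$ as a smooth function of
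$(\nabla\psi,A)$ with bounded derivatives, also near $\nabla\psi=0$.
Differentiating in $x_2$, we see that $v=\psi_{x_2}=\rho u_1>0$ solves
\[
\nabla\cdot(\ba^*\nabla v+\bb^*v)+\mathbf c^*\cdot\nabla v+d^*v=0,\qquad
\ba^*=\frac1\rho\Big({\rm Id}+\frac{M^2}{1-M^2}\,\mathbf n\otimes\mathbf n\Big).
\]
By \eqref{entropy}, $\psi(|\bb^*|+|\mathbf c^*|)+\psi^2|d^*|\le C$.

Let $\xx\in\Omega\setminus\Omega_1$ have $x_1=1$ and $y=y_0$. By \eqref{hopf},
$\psi$ increases by at least $y_0/(2C_1)$ along the vertical segment from
$y=y_0/(2C_1^2)$ to $\xx$. So $v\ge1/(2C_1)$ somewhere on this segment. The
neighborhood of the segment of width $y_0/C$ lies in $\Omega$, and $\psi$ is
comparable to $y_0$ there. Rescale by $y_0$, and apply Harnack's inequality
\cite[Theorem 8.20]{GT} along a chain of boundedly many discs. It gives
$v(\xx)\ge1/C$. Together with \eqref{near} and \eqref{far}, this proves (c).
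\end{proof}

The hypotheses of Lemma \ref{lem-apriori} hold for all $\tw^\sigma$ with the
same constants. Lemma \ref{lem-degree}, with $M_1$ small, therefore provides an
approximate solution for every admissible nondecreasing $\tw$ and every
$\delta>0$.

\subsection{Proof of Theorem \ref{thm-large}}
Let $(U_n,\chi_n)$ be the approximate solutions for the data
$(\tw^n,\delta_n)$ of \S\ref{sec-limit}. Estimate \eqref{energy} is uniform in
$n$. The walls converge locally uniformly to $b$. Along a subsequence,
$\chi_n\to\chi$ locally uniformly, and $\chi-b\ge x_1/C$. For
$x_1\ge2\delta_n$, $\chi_n'=\kappa(P(\theta_n))$ is monotone by Lemma
\ref{lem-apriori}(a). This gives the assertions about $\chi$.

Let $Q\Subset\Omega$ be a rectangle with sides parallel to the axes. By
\eqref{mach},
\[
1-M_n^2\ge\sM^2(p_S,p_S)-\sM^2(p_n,p_S)\ge(p_n-p_S)/C .
\]
Hence $\Pi_n=(p_n-p_S)^{3/2}$ is bounded in $H^1(Q)$ by \eqref{energy}. Since
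$0<\theta_n<\frac\pi2$, $\psi_n$ is monotone in each of $x_1$ and $x_2$. So is
the bounded function $A_n(\psi_n)$, which is therefore bounded in $W^{1,1}(Q)$.

We have $q_n=\mathsf q(\Pi_n,A_n)$ for a fixed continuous function
$\mathsf q\ge0$ on a compact rectangle. Approximate $\mathsf q$ uniformly by
Lipschitz functions $\mathsf q_j$ with $0\le\mathsf q_j\le\mathsf q$. For each
$j$, \eqref{energy} shows that $\mathsf q_j(\Pi_n,A_n)\theta_n$ is bounded in
$W^{1,1}(Q)$. Thus $q_n\theta_n$ is precompact in $L^1(Q)$.

Along a further subsequence, $p_n$, $A_n$, and $q_n\theta_n$ converge almost
everywhere in $\Omega$. Then so does $U_n$, including on the set where
$q_n\to0$. Extended by $U_0^-$, the functions $U_n$ are uniformly bounded, with
densities bounded below. In $\{x_1>2\delta_n\}$, they satisfy the weak forms of
\eqref{euler}, of the slip condition, and of the entropy relations. Dominated
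convergence proves (i).

Under the assumptions of (ii), $L$ and the lower bound for $p_1-p_S$ do not
depend on $n$. By Lemma \ref{lem-apriori}, the Mach numbers stay in a fixed
compact subset of $(0,1)$, so the limit is regular by \S\ref{sec-limit}. It is
uniformly H\"older continuous on $\overline\Sigma$, and
$\int_\Sigma|\nabla W|^2<\infty$ by \eqref{energy}. Hence the oscillation of
$W$ on the cross-sections of $\Sigma$ tends to $0$ at both ends. Since
$\theta=\tw$ on the bottom and $p=P(\theta)$ on the top, $W$ has the stated
limits. This completes the proof.

\section{Non-Existence of Regular Solutions}

We now prove Theorem \ref{thm-non}. By \S3, a regular solution gives a bounded
elliptic pair $(p,\theta)$ in $\Sigma$. It is continuous on $\overline\Sigma$,
and $\theta=\Theta(p)\le\tc$ on the top.

\subsection{Inclinations above the critical angle}
By the Stoilow factorization \cite[Theorem 5.5.1]{AIM}, a quasiregular map is a
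holomorphic function composed with a quasiconformal homeomorphism. Together
with the Riemann mapping theorem and Carath\'eodory's theorem, this gives
\[
p+i(\theta-\tc)=h\circ\Psi .
\]
Here $\Psi$ is a homeomorphism of $\overline\Sigma$ that preserves each end and
each side, and $h$ is bounded, holomorphic, and continuous on
$\overline\Sigma$. By \eqref{mean}, the bounded function
$\Phi(t)=\int_0^{\pi/4}\Re h\,ds$ satisfies
\[
\Phi'(t)=\Im h(t+\tfrac{i\pi}4)-\Im h(t),\qquad \Im h(t+\tfrac{i\pi}4)\le0 .
\]
If $\liminf_{x_1\to\infty}\tw>\tc$, then $\Phi'$ is bounded above by a negative
constant for large $t$. This is impossible.

If $\tw\ge\tc$, then both terms in $\Phi'$ are nonpositive, so both are
integrable. The maximum of $\Theta$ is nondegenerate, so
$|h-p_T|^2\le C|\Im h|$ on the top. Hence $h-p_T$ is square integrable there,
and its translates tend to $0$ locally in measure. The subharmonic function
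$\log|h-p_T|$ is bounded above, and so is at most the Poisson integral of its
boundary values. It follows that $h(t+is)\to p_T$ as $t\to\pm\infty$, for each
$s\in(0,\frac\pi4)$. Therefore $\Phi(-\infty)=\Phi(+\infty)$, and
$\Phi'\equiv0$. This forces $\tw\equiv\tc$, which proves (i).

\subsection{Walls that turn away from the flow}
Let $\tw$ be smooth and nonincreasing, equal to $\theta_2$ for
$x_1\le1-\frac1n$ and to $\theta_1$ for $x_1\ge1+\frac1n$. Suppose that a
regular solution exists. By Lemma \ref{lem-pair}(b),
$W\in H^1_{\rm loc}(\overline\Sigma)$. By \eqref{jac},
\begin{equation}\label{sub}
\int_\Sigma\{v,\theta\}\le0
\end{equation}
for every nonnegative $v\in H^1(\Sigma)$ of bounded support that vanishes on
the top.

First take $v=\zeta(t)^2v_0$, where $v_0=(p-p_H)_+$. This gives
$\int\zeta^2|\nabla v_0|^2\le C\int(\zeta')^2$, with $C$ depending on the
solution. Dilating $\zeta$ shows that $v_0=0$. Hence $p\le p_H$, and
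$\sM(p_H,p_H)\le M<1$. By \eqref{mach}, $p$ and $\rho q^2=\gamma pM^2$ then lie
between positive constants independent of $n$.

As in Step 2 of Lemma \ref{lem-apriori}, the bounds $m\ge1/C$ and $\rho q\le C$
give $\chi-b\ge x_1/C$. So a disc of fixed radius about $(1,b(1))$ does not
meet the shock. Let $\zeta(\xx)$ be a cutoff supported in this disc and equal
to $1$ near its center. Take $v=\zeta^2p$ in \eqref{sub}. By \eqref{jacx},
\[
\frac1C\int_\Omega\zeta^2|\nabla\theta|^2\,d\xx
\le\int_\Omega\zeta^2\{p,\theta\}\,d\xx
\le2p_H\int_\Omega\zeta|\nabla\zeta||\nabla\theta|\,d\xx .
\]
Thus $\|\zeta\nabla\theta\|_{L^2}\le C$, independently of $n$. By the trace
theorem, $\tw$ is bounded in $H^{1/2}$ on a fixed neighborhood of $x_1=1$. As
$n\to\infty$, $\tw$ tends to a step function, which is not in $H^{1/2}$. Hence
there is no regular solution for large $n$, which proves (ii).

\section{Remarks on the Remaining Questions}

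We have not proved that the solutions in Theorems \ref{thm-large} and
\ref{thm-crit} are unique on their branch, and these two theorems are
restricted to a uniform incoming flow. For the strong branch, the entropy
decreases away from the wall, which is the unfavorable sign in Step 5 of Lemma
\ref{lem-apriori}. We do not know whether those solutions can stagnate.
Likewise, sonic points are not excluded for the weak branch when
$\tw(0+)=\ts$. Finally, Theorem \ref{thm-non} concerns regular solutions only.
It does not rule out flows with a detached shock, a stagnation zone, or a sonic
or supersonic region.

\appendix
\section{The Shock Polar}

Let $M_-$ and $\theta^-$ be the Mach number and flow angle of $U^-$. Put
\[
\mathsf p=\frac p{p^-},\qquad\mu_0=\frac{\gamma-1}{\gamma+1},\qquad
\mathsf p_H=\frac{p_H}{p^-}=(1+\mu_0)M_-^2-\mu_0,\qquad a_0=1+\gamma M_-^2 .
\]
The oblique shock relations \cite{CF} (see also \cite[\S2]{FLY}) read, for
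$1<\mathsf p<\mathsf p_H$,
\begin{gather*}
\tan(\Theta-\theta^-)=\frac{\mathsf p-1}{a_0-\mathsf p}
\sqrt{\frac{\mathsf p_H-\mathsf p}{\mathsf p+\mu_0}},\\
\sin^2(\arctan\kappa-\theta^-)=\frac{\mathsf p+\mu_0}{\mathsf p_H+\mu_0},\qquad
\frac\rho{\rho^-}=\frac{\mathsf p+\mu_0}{1+\mu_0\mathsf p}.
\end{gather*}
Take $\theta^-=0$. Then $\kappa$ is increasing. So is $\sA$, because
\[
\frac{d\log\sA}{d\mathsf p}
=\frac{\mu_0(\mathsf p-1)^2}{\mathsf p(\mathsf p+\mu_0)(1+\mu_0\mathsf p)}.
\]
The derivative $\Theta'$ is a positive function times
\[
2(a_0-1)(\mathsf p_H-\mathsf p)(\mathsf p+\mu_0)
-(\mathsf p_H+\mu_0)(\mathsf p-1)(a_0-\mathsf p).
\]
This polynomial has degree at most two, is positive at $1$, and is negative at
$\mathsf p_H$. It therefore has exactly one zero in between, which is simple
and defines $p_T$. By \eqref{mach}, $\sM(p,p)$ is strictly decreasing. It is
classical that it equals $1$ at a pressure $p_S\in(p^-,p_T)$; see \cite{CF} and
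\cite[\S2]{FLY}.

\end{document}
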